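\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{thm-restate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\PCB}{P_{\text{CB}}}
\newcommand{\PWD}{P_{\text{WD}}}
\newcommand{\PCC}{P_{\text{cycle-cover}}}
\newcommand{\OPT}{\mathrm{OPT}}

\title{Cut Bases and a $3.47$-Approximation\\ for Subset Feedback Vertex Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the subset feedback vertex set problem (SFVS), we are given an undirected graph with non-negative vertex costs and a set of terminals, and we seek a cheapest set of vertices that meets every cycle through a terminal. When all vertices are terminals, this is the feedback vertex set problem (FVS), for which Chandrasekaran, Chekuri, Fiorini, Kulkarni, and Weltge gave efficiently solvable LP relaxations with integrality gap at most $2$. For SFVS, the best known approximation factor has been $8$, due to Even, Naor, and Zosin, and the best known bound on the integrality gap of an efficiently solvable relaxation has been $13$, due to Chekuri and Madan.

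We give an LP relaxation for SFVS that can be solved in polynomial time and has integrality gap at most $52/15<3.47$. It yields a deterministic $3.47$-approximation. Together with cycle cover constraints, it has gap at most $2$ on FVS instances. We also show that the gap of the Chekuri--Madan relaxation is at least $4$, which answers negatively the question of whether that gap is at most $2$. Whether SFVS admits a $2$-approximation remains open.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}\label{sec:intro}
Let $G=(V,E)$ be an undirected graph and let $T\subseteq V$ be a set of \emph{terminals}. A set $X\subseteq V$ is a \emph{subset feedback vertex set} if no cycle of $G-X$ contains a terminal. The subset feedback vertex set problem (SFVS) asks for such a set of minimum cost under given costs $c:V\to\R_{\ge0}$. It generalizes two classical problems: feedback vertex set (FVS), which is the case $T=V$, and node-weighted multiway cut. Both have $2$-approximations \cite{BBF99,BG96,GVY04}. Both also generalize vertex cover, so no constant factor below $2$ is possible under the Unique Games Conjecture \cite{KR08}.

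SFVS is less well understood than either special case. Even, Naor, Schieber, and Zosin \cite{ENSZ00} gave a logarithmic approximation for it, and a $2$-approximation for the variant in which edges are deleted. Even, Naor, and Zosin \cite{ENZ00} then gave an $8$-approximation. This factor dates from 1996 and is still listed as the best known in the recent work \cite{CCK26}. Chekuri and Madan \cite{CM16} introduced a polynomial-sized LP relaxation, based on labeling vertices by terminals, and bounded its integrality gap by $13$.

The polyhedral picture for FVS is much sharper. Chudak, Goemans, Hochbaum, and Williamson \cite{CGHW98} gave exponential-sized relaxations with integrality gap at most $2$. Chandrasekaran, Chekuri, Fiorini, Kulkarni, and Weltge \cite{CCFKW} achieved the same bound with polynomial-sized relaxations, one of which is the Chekuri--Madan relaxation specialized to FVS. They also stated an extreme point conjecture, which Chandrasekaran, Chekuri, and Kulkarni \cite{CCK26} have since proved and used for iterative rounding. Both papers name SFVS as a motivation, and \cite{CCFKW} leaves open whether the Chekuri--Madan relaxation has gap at most $2$ for SFVS. This suggests the following question.

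\begin{question}\label{q:main}
How small can the integrality gap of a polynomial-time solvable LP relaxation for SFVS be? In particular, does the Chekuri--Madan relaxation achieve $2$?
\end{question}

We show that a gap of $52/15$ is attainable, and that the Chekuri--Madan relaxation does not attain it.

\subsection{Results}

\paragraph{An ILP formulation based on cut bases.}
Call an edge of $G$ \emph{special} if it is incident to a terminal. We form a set $W$ of \emph{points} as follows. A non-special edge $uv$ contributes one point, which lies at both $u$ and $v$. A special edge $uv$ contributes two points, one at $u$ and one at $v$, which we call \emph{ports}. Let $W_v$ be the set of points at $v$, and let $S$ be the matching on $W$ that pairs the two ports of each special edge. We may assume that $S\neq\emptyset$.

For $A\subseteq W$, let $d_A(p,p')$ be $1$ if exactly one of $p,p'$ lies in $A$, and $0$ otherwise. Let $\chi(A)\in\F_2^S$ be the restriction of $d_A$ to the pairs in $S$. A \emph{cut basis} is a family $\cB$ of $|S|$ subsets of $W$ whose vectors $\chi(A)$ form a basis of $\F_2^S$. We write $d_\cB:=\sum_{A\in\cB}d_A$ and define
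\begin{align*}
D(G)&:=\operatorname{conv}\{d_\cB:\ \cB\text{ is a cut basis}\}+\R_{\ge0}^{\binom W2},\\
\PCB(G)&:=\left\{x\in[0,1]^V:\ \exists\, d\in D(G)\text{ with }
\begin{array}{ll}
d(p,p')\le 2x_v&\forall v\in V,\ p,p'\in W_v\\
d(p,p')\le 2&\forall p,p'\in W
\end{array}\right\}.
\end{align*}
We refer to $\PCB(G)$ as the cut basis polyhedron, and we consider
\begin{align}
&\min\{c^Tx:\ x\in\PCB(G)\cap\Z^V\}\quad\text{and}\tag{SFVS-IP: CB}\label{IP}\\
&\min\{c^Tx:\ x\in\PCB(G)\}.\tag{SFVS-LP: CB}\label{LP}
\end{align}
The \emph{cycle cover constraints} require $\sum_{v\in V(C)}x_v\ge1$ for every cycle $C$ through a terminal.

\begin{restatable}{theorem}{thmGap}\label{thm:gap}
\eqref{IP} is an integer linear programming formulation for SFVS. Moreover:
\begin{enumerate}[label=(\arabic*)]
\item \eqref{LP} is solvable in polynomial time and has integrality gap at most $52/15$.
\item If $T=V$, then adding the cycle cover constraints gives a polynomial-time solvable relaxation with integrality gap at most $2$.
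\end{enumerate}
\end{restatable}

The first part is our main result. The second part, which we derive from a theorem of \cite{CCFKW}, shows that the known bound for FVS is retained. The rounding procedure behind the first part is efficient.

\begin{restatable}{theorem}{thmAlg}\label{thm:alg}
For every $\epsilon>0$, SFVS has a deterministic $(52/15+\epsilon)$-approximation algorithm that runs in time polynomial in the input size and $1/\epsilon$. In particular, it has a polynomial-time $3.47$-approximation.
\end{restatable}

Undeletable vertices can be handled by fixing $x_v=0$, since the rounding never selects such a vertex.

\paragraph{The Chekuri--Madan formulation.}
Our last result answers the second part of Question~\ref{q:main}. It also shows that no analysis of that relaxation can match Theorem~\ref{thm:gap}.

\begin{restatable}{theorem}{thmCM}\label{thm:cm}
For every $\epsilon>0$, there is an SFVS instance on which the Chekuri--Madan relaxation has integrality gap at least $4-\epsilon$.
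\end{restatable}

\paragraph{Techniques.}
We first show that every point of $\PCB(G)$ has a witness $d$ that is a tree metric. Each vertex $v$ of $G$ then becomes a subtree of diameter at most $2x_v$. Our task is to cut the tree, together with the matching $S$, into a forest so that each subtree is cut with probability proportional to its diameter. A union bound does not suffice, because a subtree of small diameter can have many branches. Instead, we construct a random Lipschitz function with prescribed marginals whose lowest level marks the cuts. We show that such a function extends over a long path and over a long claw, and a discharging argument shows that one of these two configurations is always present.

Some ingredients are classical. Minimum cut bases and their relation to trees go back to Gomory and Hu \cite{GH61} (see also \cite{BHMS10}), and our uncrossing step is the usual posimodularity argument. Reducing long paths of degree-two vertices by discharging is a standard method in graph coloring \cite{CW17}.

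\paragraph{What remains open.}
We do not obtain the factor $2$, which would be best possible under the Unique Games Conjecture. Section~\ref{sec:open} states a combinatorial question whose positive answer would give gap $2$ for \eqref{LP}. Also, unlike the relaxations in \cite{CM16,CCFKW}, ours is not known to have polynomial size; we solve it with the ellipsoid method.

\paragraph{Organization.}
Section~\ref{sec:prelim} collects the known results that we use. Section~\ref{sec:cb} studies the cut basis polyhedron. Section~\ref{sec:round} gives the rounding procedure and proves Theorems~\ref{thm:gap} and~\ref{thm:alg}. Section~\ref{sec:cm} proves Theorem~\ref{thm:cm}.

\section{Preliminaries}\label{sec:prelim}
We write $y^+:=\max\{y,0\}$. In a multigraph, loops and pairs of parallel edges count as cycles. The \emph{cycle rank} of a multigraph is the dimension of its cycle space over $\F_2$. We use the following three results.

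\begin{proposition}[{\cite[Chapter 6]{GLS88}}]\label{prop:gls}
For pointed rational polyhedra whose vertices and extreme rays have polynomial encoding length, linear optimization and separation are polynomial-time equivalent. If they can be done in polynomial time for $Q\subseteq\R^n$, then any rational point of $Q$ can be written in polynomial time as a convex combination of at most $n+1$ vertices, each returned by the optimization algorithm, plus a vector in the recession cone.
\end{proposition}

\begin{proposition}[\cite{PR82}]\label{prop:odd}
Given a graph with non-negative edge weights and a non-empty vertex set $R$ of even size, one can find in polynomial time a minimum weight cut having an odd number of vertices of $R$ on each side.
\end{proposition}

\begin{proposition}[{\cite[Theorem 4]{CCFKW}}]\label{prop:wd}
Let $\PWD(G)$ be the set of $x\in\R^V_{\ge0}$ with $\sum_{v\in U}(\deg_{G[U]}(v)-1)x_v\ge|E[U]|-|U|$ for all $U\subseteq V$. Let $\PCC(G)$ be the set of $x\in\R^V_{\ge0}$ with $\sum_{v\in V(C)}x_v\ge1$ for all cycles $C$. For every $c\ge0$, the graph $G$ has a feedback vertex set of cost at most $2\min\{c^Tx:x\in\PWD(G)\cap\PCC(G)\}$.
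\end{proposition}

For $X\subseteq V$, let $\cP_X$ be the finest partition of $W$ in which each set $W_v$ with $v\notin X$ lies within one class. Let $S/\cP_X$ be the multigraph whose vertices are the classes and whose edges are the pairs in $S$.

\begin{lemma}\label{lem:partition}
$X$ is a subset feedback vertex set if and only if $S/\cP_X$ is acyclic.
\end{lemma}
\begin{proof}
Let $G'$ be obtained from $G-X$ by deleting the special edges. The classes of $\cP_X$ are the non-empty sets $\bigcup_{v\in K}W_v$ for components $K$ of $G'$, together with singletons for all other points. A special edge with an end in $X$ has a port that forms a singleton class, so it is on no cycle of $S/\cP_X$. The other special edges form the multigraph obtained from $G-X$ by contracting the components of $G'$. This multigraph has a cycle exactly when some special edge lies on a cycle of $G-X$.
\end{proof}

\section{The Cut Basis Polyhedron}\label{sec:cb}
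In this section, we show that \eqref{IP} formulates SFVS and that \eqref{LP} can be solved efficiently. We then represent each fractional solution by a tree.

\subsection{Validity and solvability}

\begin{lemma}\label{lem:valid}
The integral points of $\PCB(G)$ are exactly the indicator vectors of subset feedback vertex sets.
\end{lemma}
\begin{proof}
Let $x$ be the indicator vector of $X\subseteq V$. Suppose that $S/\cP_X$ is acyclic. The vectors $\chi(A)$ for $A\in\cP_X$ are the rows of the incidence matrix of this forest, so they span $\F_2^S$. Hence some of the classes form a cut basis $\cB$. Since the classes are disjoint, $d_\cB\le2$. Also, $d_\cB$ vanishes within $W_v$ for every $v\notin X$. Thus $x\in\PCB(G)$.

Conversely, suppose that $x\in\PCB(G)$. Then there is a cut basis $\cB$ such that $d_\cB$ vanishes within $W_v$ for every $v\notin X$. Every $A\in\cB$ is therefore a union of classes of $\cP_X$. The indicator vector of a cycle of $S/\cP_X$ would be a non-zero vector orthogonal to $\chi(A)$ for all $A\in\cB$, which is impossible. The lemma follows from Lemma~\ref{lem:partition}.
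\end{proof}

\begin{lemma}\label{lem:solve}
Linear functions can be minimized over $D(G)$ and over $\PCB(G)$ in polynomial time.
\end{lemma}
\begin{proof}
Let $\lambda$ be a weight vector on pairs of points. If $\lambda$ has a negative entry, then the minimum over $D(G)$ is unbounded. Otherwise, we need a minimum weight basis of the binary matroid represented by the vectors $\chi(A)$, where $A$ has weight $\lambda^Td_A$. The greedy algorithm repeatedly asks for a lightest $A$ such that $\chi(A)$ lies outside a given subspace $U$. This means that $z^T\chi(A)=1$ for some vector $z$ in a fixed basis of $U^\perp$. For a given $z$, the condition says that $A$ contains an odd number of the ports covered by the pairs in $z$. So each greedy step takes polynomial time by Proposition~\ref{prop:odd}.

By Proposition~\ref{prop:gls}, we can separate over $D(G)$. Hence we can optimize over the pairs $(x,d)$ that define $\PCB(G)$.
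\end{proof}

\subsection{Tree representation}

\begin{lemma}\label{lem:tree}
For every $x\in\PCB(G)$, there are a rooted tree $Y$ with edge lengths $q\ge0$ and a map $\pi:W\to V(Y)$ with the following properties.
\begin{enumerate}[label=(T\arabic*)]
\item\label{t1} Every node has at most two children, and $\pi$ maps the ports to distinct leaves.
\item\label{t2} Every node is within distance $1$ of the root.
\item\label{t3} For each $v\in V$, the subtree $Y_v$ spanned by $\pi(W_v)$ has diameter at most $2x_v$.
\item\label{t4} Let $\Gamma$ be obtained from $Y$ by adding an edge $\pi(p)\pi(p')$ of length zero for each $pp'\in S$. Then the total length of every subgraph of $\Gamma$ is at least its cycle rank.
\end{enumerate}
For rational $x$, they can be computed in polynomial time.
\end{lemma}
\begin{proof}
Among the vectors $d$ that witness $x\in\PCB(G)$, choose one minimizing the sum of its entries. Dualizing the upper bounds on $d$ shows that $d$ minimizes $\lambda^Td$ over $D(G)$ for some $\lambda$ with all entries at least $1$. Decompose $d$ using Proposition~\ref{prop:gls}. Since $\lambda>0$, we obtain a convex combination $d=\sum_i\gamma_id_{\cB_i}$ with all $\gamma_i>0$, in which every $\cB_i$ is a minimum weight cut basis for the weights $\lambda(A):=\lambda^Td_A$.

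We claim that no two sets $A,A'\in\bigcup_i\cB_i$ cross, where crossing means that all four \emph{corners} $A\cap A'$, $A\setminus A'$, $A'\setminus A$, and $W\setminus(A\cup A')$ are non-empty. For $C\subseteq W$, let $\mu(C)$ be the least $\theta\ge0$ such that $\chi(C)$ is spanned by the vectors of the sets of weight at most $\theta$. Then $\mu(C)\le\lambda(C)$. Equality holds for members of a minimum weight basis, since otherwise we could exchange the member for a lighter set. Moreover, $\mu(C\cup C')\le\max\{\mu(C),\mu(C')\}$ for disjoint $C$ and $C'$, because $\chi(C\cup C')=\chi(C)+\chi(C')$.

Suppose that $A$ and $A'$ cross. Complementing a set changes neither $\lambda$ nor $\mu$, so we may assume that $A\cap A'$ minimizes $\mu$ among the corners. Then
\[
\lambda(A)=\mu(A)\le\mu(A\setminus A')\le\lambda(A\setminus A'),
\]
and likewise $\lambda(A')\le\lambda(A'\setminus A)$. However, $\lambda(A)+\lambda(A')-\lambda(A\setminus A')-\lambda(A'\setminus A)$ equals twice the weight of the pairs between $A\cap A'$ and $W\setminus(A\cup A')$, which is positive. This proves the claim.

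Complement the sets as needed so that none contains a fixed point of $W$. They then form a laminar family. Its tree $Y$ has an edge $e_A$ for each set $A$, and comes with a map $\pi:W\to V(Y)$ such that $e_A$ separates $\pi(A)$ from $\pi(W\setminus A)$. Every leaf is in the image of $\pi$. Give $e_A$ the length $\sum_{i:A\in\cB_i}\gamma_i$. The distance between $\pi(p)$ and $\pi(p')$ is then $d(p,p')$. This gives \ref{t3} and shows that $Y$ has diameter at most $2$.

Let $H$ be a subgraph of $\Gamma$ of cycle rank $r$. As $Y$ is acyclic, restricting the cycle space of $H$ to the coordinates in $S$ gives an $r$-dimensional subspace $K\subseteq\F_2^S$. Each $\cB_i$ has at least $r$ members $A$ with $\chi(A)\notin K^\perp$. For such a member, some cycle of $H$ uses an odd number of the pairs in $\chi(A)$. These pairs and $e_A$ form a cut of $\Gamma$, so the cycle also uses $e_A$. Averaging over $i$ gives \ref{t4}.

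Finally, root $Y$ at the midpoint of a longest path, subdividing an edge if necessary. This gives \ref{t2}. To obtain \ref{t1}, move each port to a new leaf attached by an edge of length zero, and split nodes with many children using edges of length zero. These changes preserve the other properties.
\end{proof}

From now on, we identify ports with their leaves and pairs of $S$ with their edges in $\Gamma$. The graph $\Gamma$ has maximum degree at most three. By \ref{t4}, every cycle of $\Gamma$ has length at least $1$, and
\begin{equation}\label{eq:rootpaths}
\text{for all }F\subseteq S,\text{ the union of the root paths of the ports of }F\text{ has length at least }|F|.
\end{equation}

\begin{lemma}\label{lem:back}
If $Z\subseteq E(Y)$ meets every cycle of $\Gamma$, then $X:=\{v\in V:E(Y_v)\cap Z\neq\emptyset\}$ is a subset feedback vertex set.
\end{lemma}
\begin{proof}
The map $\pi$ sends each class of $\cP_X$ into a single component of $Y-Z$. A cycle of $S/\cP_X$ would thus give a closed walk in $\Gamma-Z$ that uses some edge of $S$ exactly once, and hence a cycle of $\Gamma-Z$. Now apply Lemma~\ref{lem:partition}.
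\end{proof}

\begin{lemma}\label{lem:fvs}
If $T=V$, then $\PCB(G)\subseteq\PWD(G)$.
\end{lemma}
\begin{proof}
Let $x\in\PCB(G)$ and $U\subseteq V$, and let $F\subseteq S$ correspond to $E[U]$. A vertex $v\in U$ has $j:=\deg_{G[U]}(v)$ ports in $F$. Suppose that $j\ge1$ and that these ports span a subtree of diameter $\Delta\le2x_v$. This subtree has length at most $j\Delta/2$. By \ref{t2}, its highest node is within distance $1-\Delta/2$ of the root. So the union of the root paths of these ports has length at most $1+(j-1)x_v$. This bound also holds for $j=0$, since $x_v\le1$. Summing over $v\in U$ and applying \eqref{eq:rootpaths} gives the constraint of $\PWD(G)$ for $U$.
\end{proof}

\section{Rounding}\label{sec:round}
Section~\ref{sec:unavoidable} shows that $\Gamma$ can be dismantled by removing long paths and long claws. Sections~\ref{sec:profiles} and~\ref{sec:claw} show how to extend a random solution when such a configuration is put back. Section~\ref{sec:proofs} combines these results. Throughout, we set
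\[
t:=15/26.
\]

\subsection{Unavoidable configurations}\label{sec:unavoidable}
Let $H$ be a subgraph of $\Gamma$ with minimum degree at least two. A \emph{thread} of $H$ is a path or closed path whose ends have degree three and whose inner nodes have degree two. A component of $H$ that is a cycle also counts as a thread.

\begin{lemma}\label{lem:unavoidable}
Every non-empty subgraph $H$ of $\Gamma$ with minimum degree at least two has a thread of length at least $t$, or a node of degree three whose three threads are each shorter than $t$ and have total length at least $2t$.
\end{lemma}
\begin{proof}
Suppose not. Cycles have length at least $1$, so every thread is a path with two distinct ends of degree three. Choose $t'<t$ such that every thread has length at most $t'$ and the three threads at each node of degree three have total length at most $2t'$.

Let $F:=E(H)\cap S$, and call the components of $H-F$ \emph{pieces}. A piece $U$ is a subtree of $Y$ whose leaves are ports of $F$; let $k_U\ge2$ be their number. Its highest node, the \emph{top}, has two children in $U$. Exactly $k_U-2$ other nodes have two children in $U$, and these are the nodes of $U$ that have degree three in $H$. For an edge $e$ of $U$, let $n(e)$ be the number of ports of $U$ below $e$. We have $\sum_Uk_U=2|F|$.

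\emph{A lower bound.} Let $h_U$ be the distance from the root to the top of $U$. Sum the inequality of \ref{t2} over the ports of $U$ and multiply by $\max\{1,7/k_U\}$. This gives
\[
7h_U+\sum_{e\in E(U)}n(e)q_e\le\max\{k_U,7\}.
\]
By \eqref{eq:rootpaths}, we have $|F|\le\sum_U(h_U+q(E(U)))$. Therefore
\begin{equation}\label{eq:lower}
7|F|\le\sum_U\max\{k_U,7\}+\sum_{e\in E(H)\setminus F}(7-n(e))^+q_e.
\end{equation}

\emph{Charges.} A piece $U$ is \emph{small} if $k_U\le7$ and \emph{large} otherwise. In a small piece, each node of degree three gives charge $3$ to each of its threads. In a large piece, each node with two children, including the top, gives charge $\beta_{n(e)}$ through each child edge $e$ to the thread containing $e$. Unless it is the top, it also gives charge $\alpha_{n(e)}$ through its parent edge $e$. Here $\alpha_n=\beta_n=0$ for $n\ge7$, and the other values are as follows. The row $g_n$ is explained below.
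\[
\begin{array}{c|cccccc}
n&1&2&3&4&5&6\\\hline
\alpha_n&-&3&2&2&2&1\\
\beta_n&3&2&2&1&0&0\\
g_n&0&6&11&16&21&26
\end{array}
\]

We claim that the thread containing a tree edge $e$ receives charge at least $(7-n(e))^+$. Suppose first that the thread contains an edge of $F$. Follow it from either end to the first port. Along this stretch it receives at least $3$: from the end node if the piece is small, and from the last node with two children if the piece is large. So it receives at least $6$ in total. Now suppose that the thread lies within one piece. If the piece is small, the thread again receives $6$. If the piece is large, then $e$ lies on a downward path between two consecutive nodes with two children. The function $n$ is constant on this path and is at least $2$. The two nodes give $\alpha_{n(e)}+\beta_{n(e)}=(7-n(e))^+$. This proves the claim.

\emph{An upper bound.} Let the \emph{cost} of a charge be its amount times the length of the receiving thread. By the claim, the last sum in \eqref{eq:lower} is at most the total cost. By the choice of $t'$, the charges given by a node of degree three cost at most $t'$ times the sum of the two largest of them. Hence the charges in a small piece $U$ cost at most $6t'(k_U-2)$.

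In a large piece, consider an edge $e$ with $n(e)=n\le6$. We claim that the charges given by the nodes below $e$ cost at most $t'g_n$. This is clear for $n=1$. For $n\ge2$, the first node with two children below $e$ splits the ports as $n=i+j$. By induction, the cost is at most $t'$ times
\[
g_i+g_j+(\text{sum of the two largest of }\beta_i,\beta_j,\alpha_n).
\]
This expression takes the following values, none of which exceeds $g_{i+j}$.
\[
\begin{array}{c|ccccccccc}
(i,j)&(1,1)&(1,2)&(1,3)&(2,2)&(1,4)&(2,3)&(1,5)&(2,4)&(3,3)\\\hline
\text{value}&6&11&16&16&21&21&25&25&26
\end{array}
\]
The highest edges $e$ with $n(e)\le6$ partition the ports of a large piece $U$. The nodes above these edges give non-zero charges only through these edges. The values of $g_n+\beta_n$ for $n=1,\dots,6$ are $3,8,13,17,21,26$, and each is at most $13n/3$. So the charges in $U$ cost at most $13t'k_U/3$.

Since $6t<7/2$ and $13t/3=5/2$, each piece $U$ contributes at most $7k_U/2$ to the resulting upper bound on the right side of \eqref{eq:lower}. It contributes strictly less if $k_U\ge3$. Such a piece exists because $H$ has a node of degree three. Thus $7|F|<\frac72\sum_Uk_U=7|F|$, a contradiction.
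\end{proof}

\subsection{Profiles}\label{sec:profiles}
Fix an even integer $N\ge2$ and an unweighted multigraph $H$. We call the vertices and edges of $H$ its \emph{elements}. A \emph{clearance function} $\tau$ gives each vertex a value in $\{2,4,\dots,N\}$ and each edge a value in $\{1,3,\dots,N+1\}$, so that the values of an edge and of each of its ends differ by exactly one. An edge $e$ is \emph{cut} if $\tau(e)=1$. Thus an element with a large value is far from all cut edges.

An integer $k\in[0,N]$ is \emph{admissible} for a vertex if it is even, and for an edge if it is odd. A random clearance function is \emph{light} at an element $y$ if
\[
\Pr[\tau(y)\le k]\le k/N\quad\text{for all admissible }k,
\]
and it is \emph{exact} at $y$ if equality holds for all admissible $k$. A \emph{profile} of $H$ is a random clearance function that is exact at every element and whose cut edges always meet every cycle. We enlarge the probability space with independent randomness whenever needed, and we ignore null events.

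\begin{lemma}\label{lem:fill}
Let $\tau$ be a random clearance function on a path that is light everywhere. Then there is a random clearance function $\tau'\le\tau$ that is exact everywhere. It agrees with $\tau$ wherever $\tau$ is exact.
\end{lemma}
\begin{proof}
For a single vertex, we just lower the random value until it is uniform. So assume that the path has an edge. We construct events $\cE(y,k)\supseteq\{\tau(y)\le k\}$ of probability $\min\{1,k/N\}$, for $k$ of the parity of $y$, such that $\cE(y,k)\subseteq\cE(y',k+1)$ whenever $y$ and $y'$ are incident. We proceed by decreasing $k$, and take the whole space for $k\ge N$.

For $k<N$, let $J$ be the intersection of the events $\cE(y',k+1)$ over the at most two elements $y'$ incident to $y$. Then $J\supseteq\{\tau(y)\le k\}$. If $k=N-1$, then $J$ is the whole space. Otherwise, each event $\cE(y',k+1)$ has probability $(k+1)/N$ and lies in $\cE(y,k+2)$, which has probability $(k+2)/N$. In both cases $\Pr[J]\ge k/N$. So we can choose $\cE(y,k)$ of probability $k/N$ between $\{\tau(y)\le k\}$ and $J$.

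Let $\tau'(y)$ be the least $k$ for which $\cE(y,k)$ occurs. Values of incident elements differ by at most one, and hence by exactly one because of their parities. If $\tau$ is exact at $y$, then $\tau'(y)\le\tau(y)$ have the same distribution, so they are equal.
\end{proof}

\begin{lemma}\label{lem:long}
Consider a path with at least $N/2$ edges whose ends $b,b'$ have exact random values $\tau(b),\tau(b')$. Suppose that at most one edge is selected at random, such that
\begin{enumerate}[label=(\alph*)]
\item each edge is selected with probability at most $1/N$, and
\item whenever the selected edge is the $i$th edge from an end, that end has value at most $2i$.
\end{enumerate}
Then $\tau$ extends to an exact random clearance function on the path in which the selected edge is cut.
\end{lemma}
\begin{proof}
Number the elements $0,1,\dots,M$ from $b$ to $b'$, so that $M\ge N$ and edges have odd numbers. Let $u$ be the number of the selected edge. Define
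\[
\tau(s):=\min\{\tau(b)+s,\ \tau(b')+M-s,\ 1+|s-u|,\ N+(s\bmod2)\},
\]
omitting the third term if no edge is selected. This is a clearance function in which the selected edge is cut. By (b), it has the given values at the ends. By Lemma~\ref{lem:fill}, it suffices to show that it is light.

Let $k<N$ be admissible for $s$. Put $k_1:=(k-s)^+$ and $k_2:=(k-M+s)^+$. These numbers are even, and $k_1+k_2\le k$ since $k\le M$. If $\tau(s)\le k$, then $\tau(b)\le k_1$, or $\tau(b')\le k_2$, or $s-k<u<s+k$. By (b), $u<k_1$ implies $\tau(b)\le k_1$, and $u>M-k_2$ implies $\tau(b')\le k_2$. So we may replace the third event by
\[
s-k+2k_1<u<s+k-2k_2.
\]
This range contains $k-k_1-k_2$ odd integers. By (a) and the union bound, $\Pr[\tau(s)\le k]\le k/N$.
\end{proof}

\begin{lemma}\label{lem:ear}
A profile of $H$ extends to a profile of the graph obtained by adding an isolated vertex, a pendant edge, or an \emph{ear}, that is, a new path with exactly $N$ edges between two possibly equal vertices of $H$. In the last case, some edge of the ear is always cut.
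\end{lemma}
\begin{proof}
Give an isolated vertex a uniformly random value. For a pendant edge $e=bb'$ with $b'$ new, set $\tau(b'):=\tau(b)$ and $\tau(e):=\tau(b)\pm1$ with a uniformly random sign.

For an ear, choose one of its two ends $b$ uniformly at random, and select edge number $\tau(b)/2$ from that end. Each edge is selected with probability $1/N$. The selected edge has number greater than $N/2$ from the other end. So Lemma~\ref{lem:long} applies, and every new cycle contains the selected edge.
\end{proof}

\subsection{Extending a profile over a claw}\label{sec:claw}
A \emph{claw} consists of a new vertex $o$ and three new paths, called \emph{legs}, from $o$ to vertices $b_1,b_2,b_3$ of $H$. The vertices $b_j$ need not be distinct. We require that each leg has fewer than $N$ edges and that the legs have $2N$ edges in total.

\begin{lemma}\label{lem:claw}
A profile of $H$ extends to a profile of the graph obtained by adding a claw, in such a way that at least two legs always contain a cut edge.
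\end{lemma}
\begin{proof}
Every new cycle uses two legs. So it suffices to find an exact extension that cuts two legs.

View each edge of the claw as a segment of length $1/N$, and describe positions on a leg by their distance from $o$. Let leg $j$ have length $\ell_j=1/2+a_j$, where $a_1\ge a_2\ge a_3$. Then $a_1+a_2+a_3=1/2$ and $a_1<1/2$. Hence $a_2\ge\delta:=|a_3|$.

Let $\rho_j$ be uniformly random in the interval $\left(\frac{\tau(b_j)-2}{2N},\frac{\tau(b_j)}{2N}\right]$. Then $\rho_j$ is uniform on $[0,1/2]$, and $\rho_j\le i/N$ holds if and only if $\tau(b_j)\le2i$. We call $L_j:=\ell_j-\rho_j$ the \emph{limit} of leg $j$. It is uniform on $[a_j,a_j+1/2]$. We make no assumption on the joint distribution of the limits.

\paragraph{Choosing two marks.}
Let $Z$ consist of the intervals $[\delta,a_1]$ on leg $1$ and $[\delta,a_2]$ on leg $2$. The part of $Z$ within distance $r$ of $o$ has length
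\[
I(r):=\sum_{j=1,2}(\min\{r,a_j\}-\delta)^+.
\]
Let $\theta:=a_3^++I(a_1)$. Thus $\theta=1/2-2a_3$ if $a_3\ge0$, and $\theta=\ell_3$ if $a_3<0$. When $a_3^+\le L_3\le\theta$, the \emph{companion} of $L_3$ is a point of $Z$ at the position $z$ with $I(z)=L_3-a_3^+$. Its leg is chosen uniformly among those $j\in\{1,2\}$ with $a_j\ge z$. We mark points on two different legs by one of the following rules.

\emph{Rule A, used when $L_3\le\theta$.} Toss a fair coin. On heads, mark legs $1$ and $2$ at their limits. On tails, if $L_3\ge0$, mark leg $3$ at its limit and mark the companion of $L_3$. On tails, if $L_3<0$, mark legs $1$ and $2$ at position $-L_3$.

\emph{Rule B, used when $L_3>\theta$.} This case occurs only if $a_3>0$, and then it has probability $6a_3$. Choose $z'$ uniformly from $[0,a_3]$. Order the legs by increasing limit, and choose a column of the following table with the stated probability. An entry $L$ means that the leg is marked at its limit, and an entry $z'$ means that it is marked at position $z'$.
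\[
\begin{array}{l|ccccccc}
\text{probability}&1/3&1/6&1/6&1/12&1/12&1/12&1/12\\\hline
\text{smallest limit}&-&L&L&L&L&z'&z'\\
\text{middle limit}&L&L&-&z'&-&z'&-\\
\text{largest limit}&L&-&L&-&z'&-&z'
\end{array}
\]

A mark on leg $j$ is always at a position at most $L_j$. Moreover, the marks have density $1$ along each leg, as we now check. Given the limits, each leg with a non-negative limit is marked at its limit with probability $1/2$. This gives density $1$ on $[a_j^+,\ell_j]$. The companions give density $1$ on $Z$. If $a_3>0$, Rule B marks each leg at $z'$ with probability $1/6$, which gives density $1$ on $[0,\delta]$ on all legs. If $a_3<0$, the negative values of $L_3$ give density $1$ on $[0,\delta]$ on legs $1$ and $2$.

Select the edges that contain the marks. Condition (a) of Lemma~\ref{lem:long} holds on each leg, and condition (b) holds at each $b_j$. It remains to define $\tau$ at $o$, and on leg $3$ if that leg is shorter than $1/2$.

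\paragraph{Case 1: $a_3\ge0$.}
Let $\sigma$ be the distance from $o$ to the nearest mark. We claim that $\Pr[\sigma\le r]\le2r$ for $0\le r<1/2$. Let $K$ be the number of limits that are at most $r$, and let $K'$ count only those of legs $1$ and $2$. Under Rule B, the conditional probability of $\sigma\le r$, given the limits, is at most
\begin{equation}\label{eq:ruleB}
\tfrac13\min\{1,r/a_3\}+\tfrac13K.
\end{equation}

Suppose that $r\le\theta$. Then $K=K'$ under Rule B. Under Rule A, heads gives $\sigma\le r$ with conditional probability at most $K'/2$. On tails, the nearest mark is the companion, since $I(z)\ge z-a_3$ implies $z\le L_3$. Tails therefore contributes $I(r)$ in total. Hence
\[
\Pr[\sigma\le r]\le2\min\{r,a_3\}+I(r)+\tfrac12\mathbb{E}[K']=2\min\{r,a_3\}+I(r)+\sum_{j=1,2}(r-a_j)^+=2r.
\]

Suppose that $r>\theta$. Since $\theta=a_1+a_2-a_3\ge a_1$, we have $\mathbb{E}[K]=\sum_j2(r-a_j)=6r-1$. Under both rules, the conditional probability of $\sigma\le r$ is at most $(1+K)/3$. For Rule B this follows from \eqref{eq:ruleB}. Under Rule A we have $L_3\le r$, so either $K\ge2$, or $K=1$ and only tails can give $\sigma\le r$. Taking expectations proves the claim.

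Let $\tau(o)$ be the least positive even $k$ with $\min\{\sigma,1/2\}\le k/(2N)$. This value is light by the claim, and we lower it to an exact value. Condition (b) of Lemma~\ref{lem:long} now holds at $o$. We apply that lemma to all three legs.

\paragraph{Case 2: $a_3<0$.}
Here $\ell_3=1/2-\delta$ and Rule A is always used. Consider a point $y$ of leg $3$ at distance $u$ from $o$ and distance $w=\ell_3-u$ from $b_3$. Let $f(y)$ be the minimum of $1/2$, of $\rho_3+w$, and of the distance in the claw from $y$ to the nearest mark. The function $f$ is $1$-Lipschitz. Every mark is at distance at least $\rho_3$ from $b_3$, so $f(b_3)=\rho_3$. We claim that $\Pr[f(y)\le r]\le2r$ for $0\le r<1/2$.

Put $s:=r-u$ and $Q:=\sum_{j=1,2}(s-a_j)^+$. By the union bound, heads contributes at most $(r-w)^++Q$. On tails, the marks other than the companion are at distance $|\rho_3-w|$ from $y$. So tails contributes at most the length of the set
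\[
R:=\big([w-r,\,w+r]\cup[\ell_3-I(s),\,\ell_3]\big)\cap[0,1/2]
\]
of possible values of $\rho_3$; the second interval accounts for the companion.

If $s\le\delta$, then $Q=I(s)=0$ and $R$ has length at most $2r-(r-w)^+$. The claim follows.

If $s>\delta$, then $I(s)+Q=2(s-\delta)$. Also $Q\le s-\delta$: if $Q$ has at most one positive term, this follows from $a_2\ge\delta$, and otherwise $Q=2s-1/2-\delta\le s-\delta$. The length of $R$ is at most $\max\{1/2-(w-r)^+,\ \delta+I(s)\}$. Using $1/2-w=u+\delta$, we obtain
\begin{align*}
(r-w)^++Q+\tfrac12-(w-r)^+&=r+u+\delta+Q\le2r,\\
(r-w)^++Q+\delta+I(s)&\le(u+\delta)+2s-\delta\le2r.
\end{align*}
This proves the claim.

Identify each edge of leg $3$ with its midpoint. For an element $y$ of leg $3$, let $\tau(y)$ be the least positive $k$ of the parity of $y$ with $f(y)\le k/(2N)$. This is a light clearance function on leg $3$. It agrees with the given value at $b_3$, and it cuts the selected edge of leg $3$ if there is one. Make it exact by Lemma~\ref{lem:fill}. Since $f(o)$ is at most the position of every mark, condition (b) of Lemma~\ref{lem:long} holds at $o$. We apply that lemma to legs $1$ and $2$.
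\end{proof}

\subsection{Proofs of Theorems \ref{thm:gap} and \ref{thm:alg}}\label{sec:proofs}

\begin{lemma}\label{lem:round}
Let $x\in\PCB(G)$ be rational, let $m$ be the number of edges of the tree from Lemma~\ref{lem:tree}, and let $N\ge2$ be even. In time polynomial in $N$ and in the sizes of the instance and of $x$, we can find a subset feedback vertex set $X$ contained in the support of $x$ with
\[
c(X)\le\frac{52}{15}\,c^Tx+\frac mN\sum_{v:\,x_v>0}c_v.
\]
\end{lemma}
\begin{proof}
For each edge $e$ of $\Gamma$, let $w_e:=\lceil Nq_e/t\rceil$. For a subgraph $H$ of $\Gamma$, let $H_w$ be obtained by replacing each edge $e$ with a path of $w_e$ edges, contracting $e$ if $w_e=0$.

\emph{Existence of a profile.} Dismantle $\Gamma$ by repeating the following step. If there is a node of degree at most one, remove it. Otherwise, apply Lemma~\ref{lem:unavoidable}. In its first case, remove the edges and inner nodes of the thread, keeping one node if the thread is a whole component. In its second case, remove the node together with the edges and inner nodes of its three threads.

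We reverse these steps and extend a profile of $H_w$ as $H$ grows. Restoring a node of degree at most one adds an isolated vertex or pendant edges. Restoring a thread adds a path with at least $N$ edges, which we build from pendant edges and one ear.

Restoring a node with three threads adds paths with $n_1,n_2,n_3$ edges. Each thread is shorter than $t$ and their total length is at least $2t$, so $\sum_j\min\{n_j,N\}\ge2N$. Choose integers $0\le n_j'\le\min\{n_j,N\}$ with sum $2N$. Add the outer $n_j-n_j'$ edges of each path as pendant edges. If all $n_j'<N$, the rest is a claw. If some $n_j'=N$, the other two paths together form an ear, after which the third is also an ear. By Lemmas~\ref{lem:ear} and~\ref{lem:claw}, the graph $\Gamma_w$ has a profile $\tau$.

\emph{From the profile to a solution.} Let $Z$ be the set of edges of $Y$ whose paths contain a cut edge. Every cycle of $\Gamma$ has positive length, so it becomes a non-empty closed trail of $\Gamma_w$ and therefore meets $Z$. Lemma~\ref{lem:back} turns $Z$ into a subset feedback vertex set $X$.

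The graph $\Gamma_w$ arises from the tree $Y_w$ by identifying vertices, so we may view $\tau$ as a clearance function on $Y_w$. Let $k$ be the number of edges on a longest path of $(Y_v)_w$. By \ref{t3}, we have $k\le2Nx_v/t+m$. If $x_v=0$, then $k=0$ and $v\notin X$. Let $y$ be the center of $(Y_v)_w$, which is a vertex if $k$ is even and an edge if $k$ is odd. Every edge of $(Y_v)_w$ is within $k-1$ incidence steps of $y$. So $v\in X$ implies $\tau(y)\le k$, and
\[
\Pr[v\in X]\le\frac kN\le\frac{52}{15}\,x_v+\frac mN.
\]
Thus the claimed bound holds in expectation.

\emph{Running time.} The graph $\Gamma_w$ has $O(mN)$ edges. We maintain the profile as an explicit distribution over polynomially many clearance functions. Consider one of the operations of Lemmas~\ref{lem:ear} and~\ref{lem:claw}. Let $\Sigma$ be the set of all extensions of the functions in the current support that cut an edge of the new ear, or cut two legs of the new claw, as applicable. Encode each member of $\Sigma$ by the indicators of the events $\tau(y)\le k$, over all elements $y$ and admissible $k$. The two lemmas say that the vector with entries $k/N$ lies in the convex hull of these encodings.

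We can optimize any linear function over $\Sigma$ in polynomial time. To do so, enumerate the old function and, for a claw, the value at its center and the two legs to be cut. Then use dynamic programming along each new path, recording the current value and whether an edge has been cut. By Proposition~\ref{prop:gls}, we can compute a new profile whose support size is at most one more than the number of indicators. At the end, we return the cheapest set $X$ arising from the support.
\end{proof}

We now restate and prove the two theorems.

\thmGap*
\begin{proof}
Lemmas~\ref{lem:valid} and~\ref{lem:solve} give validity and solvability. Apply Lemma~\ref{lem:round} to an optimal vertex $x$ of $\PCB(G)$ and let $N$ tend to infinity. This shows that the optimum of SFVS is at most $\frac{52}{15}c^Tx$. For the second part, the cycle cover constraints are valid and can be separated by a shortest cycle computation. The bound of $2$ follows from Lemma~\ref{lem:fvs} and Proposition~\ref{prop:wd}.
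\end{proof}

\thmAlg*
\begin{proof}
We may assume that the empty set is not feasible. For each $v^*\in V$, solve \eqref{LP} with the additional constraints $x_v=0$ for all $v$ with $c_v>c_{v^*}$. If this LP is feasible, apply Lemma~\ref{lem:round} with the least even $N\ge\max\{2,m|V|/\epsilon\}$. Return the cheapest set found.

Let $\OPT$ be the optimum cost. When $v^*$ is a most expensive vertex of an optimal solution, the LP has value at most $\OPT$. The additive term in Lemma~\ref{lem:round} is then at most $\epsilon c_{v^*}\le\epsilon\,\OPT$.
\end{proof}

\section{The Chekuri--Madan Formulation}\label{sec:cm}
We recall the relaxation of \cite{CM16} in the slightly strengthened form given in \cite{CCFKW}. It applies to connected instances of the following kind. Each terminal $s_i$ has exactly two neighbors $a_i$ and $b_i$, called pivots. No two terminals are adjacent or share a neighbor, and each cycle through a terminal contains at least two terminals. There is a root $r$ of degree one. Terminals, pivots, and the root cannot be deleted.

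There is a label for each terminal and an additional root label $0$. Each non-terminal $u$ has non-negative variables $x_u$ and $z_{u,i}$. For $i\neq0$, the variable $z_{u,i}$ may be positive only if $s_i$ can be reached from $u$ without passing through another terminal. Undeletable vertices have $x_u=0$. The LP minimizes $c^Tx$ subject to the cycle cover constraints, $z_{r,0}=1$, and
\begin{align*}
x_u+\sum\nolimits_iz_{u,i}&=1&&\text{for each non-terminal }u,\\
z_{a_i,i}+z_{b_i,i}&=1&&\text{for each terminal }s_i,\\
x_u+z_{u,i}&\ge z_{v,i}&&\text{for each label $i$ and each ordered pair of adjacent non-terminals }u,v.
\end{align*}

\thmCM*
\begin{proof}
Let $n\ge2$. For each $i\in[n]$, create a path of undeletable vertices, called row $i$:
\[
a_{i0},\,s_{i0},\,b_{i0},\,w_{i1},\,a_{i1},\,s_{i1},\,b_{i1},\,w_{i2},\,\dots,\,w_{in},\,a_{in},\,s_{in},\,b_{in}.
\]
The vertices $s_{ij}$ are the terminals. For $i,j\in[n]$, add a path $w_{ij},g_{ij},u_{ij}$, where the new vertices $g_{ij}$ and $u_{ij}$ have cost $1$. For each $j$, turn $u_{1j},\dots,u_{nj}$ into a clique, called column $j$. Finally, add a path $u_{11},h,r$, where $h$ has cost $0$.

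A cycle through a terminal $s_{ij}$ must use another terminal $s_{i'j}$. It also leaves row $i$ through two different columns, and it contains at least two vertices of each of them. In particular, the instance is of the required kind.

\emph{Integral solutions.} Let $X$ be a feasible solution. View the pairs $(i,j)$ with $g_{ij},u_{ij}\notin X$ as edges of the complete bipartite graph on rows and columns. A cycle of such edges would give a cycle through a terminal that avoids $X$. So there are at most $2n-1$ such pairs, and $X$ costs at least $(n-1)^2$.

\emph{A fractional solution.} Let $\eta:=1/(8(n-1))$. Call the labels of $s_{i,j-1}$ and $s_{ij}$ the \emph{own labels} of $(i,j)$. We set the variables as follows, with all others equal to zero.
\begin{itemize}
\item The vertices $b_{i,j-1}$, $w_{ij}$, and $a_{ij}$ have $z$-value $1/2$ on each own label of $(i,j)$.
\item The vertex $g_{ij}$ has $x$-value $\eta$, and $z$-value $(1-\eta)/2$ on each own label.
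\item The vertex $u_{ij}$ has $x$-value $1/4$ and $z$-value $1/4$ on each own label. It has $z$-value $\eta$ on each of the $2(n-1)$ own labels of the pairs $(i',j)$ with $i'\neq i$.
\item The end pivots $a_{i0}$ and $b_{in}$ have $z$-value $1/2$ on the label of their terminal and $1/2$ on label $0$.
\item Finally, $x_h=1$ and $z_{r,0}=1$.
\end{itemize}
Only permitted labels are used, and all equations hold. The edge constraints within a column hold because every $z$-value there is at most $1/4$. On the edges $w_{ij}g_{ij}$ and $g_{ij}u_{ij}$, the constraints for the own labels follow from
\[
\tfrac14\le\tfrac{1-\eta}2\le\tfrac12\le\eta+\tfrac{1-\eta}2\qquad\text{and}\qquad\tfrac14+\tfrac14=\tfrac12.
\]
For the other labels, they hold because the $x$-value of $g_{ij}$ is $\eta$. The remaining edge constraints are immediate. Each cycle through a terminal contains four column vertices, so the cycle cover constraints hold as well.

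This solution costs $n^2(1/4+\eta)$. The ratio $(n-1)^2/(n^2(1/4+\eta))$ tends to $4$ as $n$ grows.
\end{proof}

\section{An Open Question}\label{sec:open}
Our factor is the product of the $2$ in \ref{t3} and $1/t=26/15$. The second factor arises because we can extend profiles only over ears and claws. We do not know whether it is needed.

\begin{question}\label{q:profile}
Let $N$ be even, and let $H$ be a multigraph in which every subgraph has at least $N$ times as many edges as its cycle rank. Does $H$ have a profile?
\end{question}

The condition is necessary, because a profile cuts each edge with probability $1/N$. By \ref{t4}, it holds for $\Gamma_w$ with $w_e=\lceil Nq_e\rceil$. A positive answer would therefore show that \eqref{LP} has integrality gap at most $2$.

\end{document}
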